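\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{claim}{Claim}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\x}{\mathbf{x}}

\begin{document}
\title{Existence of bound states with prescribed symmetry group for a scalar field equation via penalization method}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper deals with the scalar field equation
$$
\left\{\begin{array}{l}
-\Delta u=g(u)\quad\mbox{in }\R^N,\\
u\in H^1(\R^N),
\end{array}\right.
$$
where $N\ge2$ and $g$ is a continuous odd function of Berestycki--Lions type with $g(s)=-s+O(|s|^{1+\alpha})$ near $0$. By a penalization argument we determine the finite symmetry groups of its solutions. A finite group of isometries, acting with signs, is the full symmetry group of a solution if and only if no hyperplane reflection in it has sign $-1$. In particular, there are solutions with no symmetry in every dimension.
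\end{abstract}

\section{Introduction}

The semilinear elliptic problem
$$
-\Delta u=g(u)\quad\mbox{in }\R^N,\qquad u\in H^1(\R^N),\eqno{(P)}
$$
with $N\ge 2$ and $g$ continuous and odd, has long been a model problem for variational methods. For $g(s)=-s+|s|^{r-1}s$ it describes the standing waves $\psi(x,t)=e^{it}u(x)$ of the equation
$$
i\partial_t\psi+\Delta\psi+|\psi|^{r-1}\psi=0.\eqno{(NLS)}
$$
Radial solutions were obtained by Strauss \cite{St}, Berestycki and Lions \cite{BL}, and Berestycki, Gallou\"et and Kavian \cite{BGK}.

In \cite[Part II, Section 10.8]{BL}, Berestycki and Lions asked about solutions that are not radial. Bartsch and Willem \cite{BW} found such solutions for $N=4$ and $N\ge6$, and Lorca and Ubilla \cite{LU} for $N=5$. Later, Mederski \cite{Me}, Jeanjean and Lu \cite{JL}, and Ji and Luo \cite{JiLuo} treated general nonlinearities for $N\geq4$. These works impose an infinite symmetry group in order to gain compactness.

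A finite group gives no compactness, and much less is known in that case. Musso, Pacard and Wei \cite{MPW} built solutions invariant under $D_k\times O(N-2)$, $k\ge7$, by placing many positive and negative bumps along a planar graph. Ao, Musso, Pacard and Wei \cite{AMPW} developed a theory of such planar networks, in the spirit of Kapouleas' construction of constant mean curvature surfaces \cite{Ka}. They proved that $\Delta u-u+u^3=0$ has finite energy solutions in $\R^2$ with no symmetry. Both papers use a Lyapunov--Schmidt reduction and need a nondegenerate ground state. For $N\ge3$ a planar configuration of bumps is always symmetric, and we have found no example in the literature of a solution without symmetry, even for a pure power. On the negative side, the half-space theorem of Esteban and Lions \cite{EL} shows that a nontrivial solution cannot be odd across a hyperplane.

A different line of work concerns equations with a potential. In \cite{DF}, del Pino and Felmer modified the problem outside a chosen set $\Lambda$, solved the modified problem by a minimax argument, and then showed that the solution does not feel the modification. Alves and Ji \cite{AJ} carried out this scheme for the logarithmic Schr\"odinger equation, whose functional is not smooth. They split the nonlinearity into an absorbing part and a superlinear part, and they removed the penalization by pointwise estimates. The equation is never linearized.

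Our aim is to use this scheme to decide which finite groups are symmetry groups of solutions of $(P)$. With $G(s)=\int_0^sg$, the hypotheses are:
\begin{itemize}
\item[$(g1)$] $g\in C(\R,\R)$ is odd, and $g(s)=-s+O(|s|^{1+\alpha})$ as $s\to0$, for some $\alpha\in(0,1]$;
\item[$(g2)$] $\limsup_{s\to+\infty}g(s)s^{-\frac{N+2}{N-2}}\le0$ if $N\ge3$, and $\limsup_{s\to+\infty}g(s)e^{-as^2}\le0$ for all $a>0$ if $N=2$;
\item[$(g3)$] $G(\zeta)>0$ for some $\zeta>0$.
\end{itemize}
Any negative slope at $0$ reduces to $-1$ by a dilation. The energy is
$$
I(u)=\frac12\int|\nabla u|^2dx-\int G(u)\,dx .
$$

\begin{definition}
A bound state is a weak solution $u\neq0$ of $(P)$ that belongs to $L^\infty(\R^N)$. Its symmetry group ${\rm Sym}(u)$ consists of the pairs $(T,\sigma)$, with $T$ an isometry of $\R^N$ and $\sigma=\pm1$, such that $u\circ T=\sigma u$.
\end{definition}

Bound states decay exponentially, and every such $T$ fixes the centre of mass of $u^2$. So, after a translation, ${\rm Sym}(u)$ is the graph of a homomorphism from a subgroup of $O(N)$ to $\{\pm1\}$. We prove the following result.

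\begin{theorem}\label{main}
Let $N\ge2$ and assume $(g1)$--$(g3)$. Let $\Gamma\subset O(N)$ be a finite group and $\chi:\Gamma\to\{\pm1\}$ a homomorphism. The following are equivalent:
\begin{itemize}
\item[(i)] $\chi(\gamma)=1$ for every hyperplane reflection $\gamma\in\Gamma$;
\item[(ii)] some bound state satisfies $u\circ\gamma=\chi(\gamma)u$ for all $\gamma\in\Gamma$;
\item[(iii)] there are sign-changing bound states $u_k$ with $I(u_k)\to+\infty$ and
$${\rm Sym}(u_k)=\{(\gamma,\chi(\gamma)):\gamma\in\Gamma\}.$$
\end{itemize}
\end{theorem}

\begin{corollary}
For every $N\ge2$, problem $(P)$ has infinitely many noncongruent bound states with trivial symmetry group, and infinitely many with $u(-x)=-u(x)$.
\end{corollary}

The classification appears to be new even for the cubic equation in $\R^2$ and $\R^3$. No uniqueness or nondegeneracy of ground states is assumed. We do not treat infinite groups. Also, $(g1)$ is stronger at the origin than the condition in \cite{BL}, and it excludes the logarithmic nonlinearity.

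Since $(P)$ has no potential, our set $\Lambda$ is not a region of $\R^N$. It is a convex set of configurations of bumps, and the penalization acts on their barycentres. The local deformation argument follows S\'er\'e \cite{Se} and Byeon and Jeanjean \cite{BJ}, here with a number of bumps tending to infinity. Barycentres were used to control interacting bumps in \cite{CPS,BT}. Placing chains of bumps along a balanced network is the idea of \cite{MPW,AMPW}, and a nonvanishing condition on a quantity like (\ref{h}) appears in \cite{AMPW}. We need this quantity to be large, because without uniqueness we know the interaction of two bumps only up to a bounded factor. Lemma \ref{net} builds suitable networks for every group and every dimension, using the notion of prestress stability from rigidity theory \cite{CW}.

Section 2 collects facts on ground states and constructs the networks. Section 3 introduces the modified problem and solves it. Section 4 removes the penalization and proves Theorem \ref{main}.

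\medskip
\noindent\textbf{Notation:}
\begin{itemize}
\item $B_r(y)$ is the open ball of radius $r$ about $y$, and $B_r=B_r(0)$. Integrals without a domain are over $\R^N$.
\item $\|\cdot\|$ is the norm of $H^1=H^1(\R^N)$, and $\|u\|_*=\sup_y\|u\|_{L^2(B_1(y))}$.
\item $C$ and $c$ are positive constants that may change from line to line.
\item A rigid field is a map $V(x)=Ax+b$ with $A$ skew-symmetric.
\end{itemize}

\section{Preliminaries}

Let $P(u)=\frac{N-2}2\int|\nabla u|^2-N\int G(u)$. We rely on the following known facts; see \cite{BL,BGK,JT} for the first two and \cite{BJM} for the last.

\begin{proposition}\label{known}
Let $g$ be bounded and satisfy $(g1)$ and $(g3)$. Every solution of $(P)$ satisfies $P(u)=0$. The number
$$c_0=\inf\{I(u):u\in H^1\setminus\{0\},\ P(u)=0\}$$
is positive and is attained by a positive solution. Every positive solution with energy $c_0$ is, after a translation, radial and nonincreasing.
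\end{proposition}

Let $S$ be the set of positive radial solutions with energy $c_0$. For $M_0\ge\zeta$, let $g_{M_0}$ be the odd function equal to $g(\min\{s,M_0\})$ for $s\ge0$.

\begin{lemma}\label{trunc}
The sets $S$ associated with $g_{M_0}$ are bounded in $L^\infty$, uniformly in $M_0$. Each is compact in $H^1$, and its elements satisfy $w+|\nabla w|\le Ce^{-|x|/2}$.
\end{lemma}

\begin{proof}
There is $v\ne0$ with $|v|\le\zeta$ and $P(v)=0$. Hence $\int|\nabla w|^2=Nc_0\le C$ for $w\in S$, with $C$ independent of $M_0$. Choose $s_0$ with $G(s)\le-s^2/4$ on $[0,s_0]$. The function $\frac12w'^2+G(w)$ is nonincreasing in $r=|x|$, so it is nonnegative. Thus $w(0)>s_0$, and $-w'\ge w/\sqrt2$ for $r\ge R$, where $w(R)=s_0$. It follows that $C\ge R^{N-1}\int_R^\infty w'^2dr\ge cR^{N-1}$, so $R\le C$.

Put $M=w(0)$ and $B=1+\max_{[0,M]}g$. Since $-\Delta w\le B$, we have $w\ge M/2$ for $r\le\varrho=(NM/B)^{1/2}$. If $M>4s_0$, the capacity of $B_\varrho$ in $B_R$ gives $M^2\varrho^{N-2}\le C$ for $N\ge3$, and $M^2\le C\log(R/\varrho)$ for $N=2$. By $(g2)$, these fail for large $M$. The remaining assertions follow from elliptic estimates.
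\end{proof}

We fix $M_0$ above this bound and write $g$ for $g_{M_0}$. The solutions we construct will satisfy $|u|<M_0$. Set $f(s)=g(s)+s$.

\begin{lemma}\label{amp}
The function $A(w)=\int f(w)e^{x_1}dx$ is continuous and positive on $S$.
\end{lemma}

\begin{proof}
By comparison, $w\le C_\varepsilon e^{-(1-\varepsilon)|x|}$ on $S$ for every $\varepsilon>0$, which gives continuity. Let $m(r)$ be the mean of $e^{x_1}$ over $\partial B_r$. Then $\Delta m=m$, so
$$W(r):=\int_{B_r}f(w)e^{x_1}dx=|\partial B_r|(wm'-w'm)\ge|\partial B_r|\,wm'>0 .$$
Hence $|W'|\le Cw^\alpha W$ for $r\ge1$, and $\log W$ has a finite limit.
\end{proof}

Let $k$ be the Green function of $-\Delta+1$ and $\Psi(r)=r^{(1-N)/2}e^{-r}$. Then $-k'(r)=c_N\Psi(r)(1+O(1/r))$ with $c_N>0$. We put
\begin{equation}\label{C0}
C_0=1+\max_{w,\tilde w\in S}\big|\log\big(c_NA(w)A(\tilde w)\big)\big| .
\end{equation}

\begin{lemma}\label{path}
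Given $w\in S$, there is a continuous path of radial functions $U_s\in H^1$, defined for small $|s|$, with $U_0=w$ and with $I(U_s)<c_0$ and $sP(U_s)<0$ for $s\neq0$. The functions $U_s$ and $\nabla U_s$ decay exponentially, uniformly in $s$.
\end{lemma}

\begin{proof}
If $N\ge3$, take $U_s=w(\cdot/(1+s))$. If $N=2$, the function $\phi(s)=\int G((1+s)w)$ has $\phi(0)=0$ and $\phi'(0)=2c_0$. Take $U_s=(1+s)w(\cdot/t_s)$, where $t_s^2=((2s+s^2)c_0+s^2)/\phi(s)\to1$. Then $I(U_s)=c_0-s^2$ and $P(U_s)=-2t_s^2\phi(s)$.
\end{proof}

We separate the absorbing part of $g$ from the superlinear part by writing
\begin{equation}\label{split}
g(s)s\le-\tfrac12s^2+C_1|s|^{2+4/N},\qquad |g(s)|\le C|s| .
\end{equation}
The Gagliardo--Nirenberg inequality on unit balls gives $\delta_0>0$ with the following property. If $W>0$, $|\nabla W|\le W$, and $\|u\|_{L^2(B)}\le\delta_0$ for every unit ball $B$ meeting a set $E$, then
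\begin{equation}\label{GN}
C_1\int_EW|u|^{2+4/N}\le\frac1{20}\int W(|\nabla u|^2+u^2).
\end{equation}

\begin{lemma}\label{comp}
Let $v_j\in H^1$ satisfy $\|v_j\|_*\le C$, and $\|v_j\|_{L^2(B_1(y))}\le\delta_0$ for $|y|\ge R$. If $I'(v_j)$ is bounded in $H^{-1}$, then $(v_j)$ is bounded. If $I'(v_j)$ converges, then $(v_j)$ has a convergent subsequence.
\end{lemma}

\begin{proof}
Testing with $v_j$ and using (\ref{split}) and (\ref{GN}) gives the bound. Next let $\eta$ vanish on $B_r$ and equal $1$ outside $B_{2r}$, with $0\le\eta\le1$ and $|\nabla\eta|\le2/r$. Test with $\eta v_j$ and take $W=\eta+2/r$. If $I'(v_j)$ converges, this shows that $\int_{|x|>2r}v_j^2\to0$ as $r\to\infty$, uniformly in $j$. So a subsequence converges in $L^2$. Then $(-\Delta+1)v_j=I'(v_j)+f(v_j)$ converges in $H^{-1}$.
\end{proof}

We now turn to networks. A \emph{network} consists of a finite simple graph $(\mathcal V,\mathcal E)$ on which $\Gamma$ acts, $\Gamma$-invariant real numbers $\omega_e$ ($e\in\mathcal E$) called densities, and an element $p$ of
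$$X=\{q:\mathcal V\to\R^N:\ q_{\gamma v}=\gamma q_v\mbox{ for all }\gamma,v\}.$$
For an edge $e=vw$, oriented arbitrarily, put $\partial_eq=q_w-q_v$, $L_e(q)=|\partial_eq|$ and $L_e=L_e(p)$. The tension of $e$ is $a_e=\omega_eL_e$. The edge is a \emph{cable} if $a_e>0$ and a \emph{strut} if $a_e<0$. Let
$$Q(q,q')=\sum_e\omega_e\,\partial_eq\cdot\partial_eq' .$$
A \emph{flex} is a $q\in X$ with $\partial_ep\cdot\partial_eq=0$ for all $e$. A \emph{stress} is a $\Gamma$-invariant family $(b_e)$ with $\sum_eb_e\,\partial_ep\cdot\partial_eq=0$ for all $q\in X$. We denote by $\mathcal T$ the space of flexes $v\mapsto V(p_v)$, where $V$ is a rigid field commuting with $\Gamma$.

\begin{definition}
A network is balanced if $\omega$ is a stress. It is nondegenerate if, in addition, every stress is a multiple of $\omega$ and the restriction of $Q$ to the flexes has null space $\mathcal T$. It is admissible if, in addition:
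\begin{itemize}
\item[$(N1)$] all $a_e\ne0$, all vertices have degree at least $3$, and the segments $[p_v,p_w]$, $vw\in\mathcal E$, meet only at common vertices, at angles larger than $\pi/3$;
\item[$(N2)$] there are signs $\sigma_v$ with $\sigma_{\gamma v}=\chi(\gamma)\sigma_v$ that agree at the two ends of each cable;
\item[$(N3)$] every graph automorphism that preserves each $\Gamma$-orbit of edges agrees with an element of $\Gamma$ on a set of vertices spanning $\R^N$ affinely.
\end{itemize}
\end{definition}

In a balanced network $\sum a_eL_e=Q(p,p)=0$. We normalize $\omega$ so that the numbers $|a_e|L_e$ add up to $1$ over the cables, and hence also over the struts. Then we set
\begin{equation}\label{h}
h=-\sum_ea_eL_e\log|a_e| .
\end{equation}

\begin{lemma}\label{net}
If (i) of Theorem \ref{main} holds, there are admissible networks with $h$ arbitrarily large.
\end{lemma}

\begin{proof}
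We build one balanced body, place copies of it along an orbit of $\Gamma$, and join the copies by weak links.

\smallskip
\noindent\emph{Step 1: the body.} Let $v_0,\dots,v_N$ be the vertices of a regular simplex inscribed in the unit sphere. Let $\Sigma$ be the union of the great circle arcs joining them. Each arc has length $\vartheta=\arccos(-1/N)<\pi$. Subdivide the arcs with small mesh $\mu$. For consecutive points $v,w$ at angular distance $t_{vw}$, put $c_{vw}=1/\sin t_{vw}$. The unit tangents of $\Sigma$ issuing from any point add up to zero, so
\begin{equation}\label{bal}
\sum_wc_{vw}(v-w)=\kappa_vv,\qquad \kappa_v=\sum_w\tan(t_{vw}/2)\in(0,N\mu].
\end{equation}
For $0<\rho<1/2$, the body has vertices $v$ and $\rho v$, and three kinds of edges:
\begin{itemize}
\item outer chords $[v,w]$, with density $-c_{vw}$;
\item inner chords $[\rho v,\rho w]$, with density $c_{vw}/\rho$;
\item spokes $[\rho v,v]$, with density $\kappa_v/(1-\rho)$.
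\end{itemize}
It is balanced by (\ref{bal}), and its angles are at least $\pi/2-O(\mu)$. Before normalization, the chords have $|a_e|=1/\cos(t_{vw}/2)\in[1,2]$ and the spokes have $a_e=\kappa_v$. The spokes carry the fraction $1-\rho$ of the sum of $a_eL_e$ over the cables. Therefore
\begin{equation}\label{hbig}
h\ge\tfrac12\log\frac1{N\mu}-\log2 .
\end{equation}

\noindent\emph{Step 2: the links.} There are none if $\Gamma$ is trivial. Fix $o\in\R^N$ with trivial stabilizer. Join two points of $\Gamma o$ unless a third point of $\Gamma o$ is strictly closer to both than they are to each other. This is the relative neighbourhood graph of \cite{To}. It is connected, by induction on the distance. So the set $\Gamma_0$ of those $\gamma$ for which $\gamma o$ is joined to $o$ generates $\Gamma$. Two edges cannot cross. Indeed, they would be the diagonals of a convex quadrilateral, and a vertex with angle at least $\pi/2$ would rule out the opposite diagonal.

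For $\gamma\in\Gamma_0$, let $\nu_\gamma$ be the unit vector from $o$ to $\gamma o$, and $\pi_\gamma$ the orthogonal projection onto $\nu_\gamma^\perp$. Call $x\in\Sigma\setminus\{v_i\}$ \emph{$\gamma$-good} if the unit tangent $\tau(x)$ satisfies $|\tau(x)\cdot\nu_\gamma|<1/2$.

The $\gamma$-good points span $\R^N$ affinely. To see this, note that on the arc from $v_i$ to $v_j$ we have $v_j-v_i=\tan(\vartheta/2)(\tau(v_i)+\tau(v_j))$. If this arc has no good point, then $(\nu_\gamma\cdot(v_j-v_i))^2\ge\frac{N+1}{N-1}$. The sum of these squares over all $i<j$ equals $(N+1)^2/N$. So fewer than $N$ arcs lack good points, and every $v_i$ is an end of an arc that has some. A subarc spans the plane of its arc affinely, and the assertion follows.

We place a copy of the body, scaled by $\varepsilon$, at $o$, and take its images under $\Gamma$. From each set $\{\gamma,\gamma^{-1}\}\subset\Gamma_0$ we keep one element $\gamma$. For it we choose finitely many pairs $(x,y)$, with $x$ $\gamma$-good and $y$ $\gamma^{-1}$-good. If $\gamma$ is a reflection we take $y=x$. The links are the segments from $o+\varepsilon x$ to $\gamma(o+\varepsilon y)$ and their images. If $\gamma$ is an involution, one of these images corresponds to $(y,x)$. We require:
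\begin{itemize}
\item[(a)] The half-lines $x+[0,\infty)\nu_\gamma$ and $y+[0,\infty)\nu_{\gamma^{-1}}$, counted once for a reflection, are pairwise disjoint. Each misses $0$, meets $\Sigma$ only at its initial point, and misses the segments from $0$ to the other initial points.
\item[(b)] If $(x,y)$ and $(x',y')$ are different links between the bodies at $o$ and $\gamma o$, the segment from $\pi_\gamma(x-x')$ to $\pi_\gamma\gamma(y-y')$ misses $0$.
\item[(c)] The pairs chosen for $\gamma$ split into two families, each with the following property. If the two bodies move by rigid fields $V$ and $V^\gamma=\gamma V\gamma^{-1}$, and the links of the family keep their lengths to first order, then $V=V^\gamma$.
\end{itemize}

We choose the pairs one at a time. If $N=2$, we take $x$ near $\nu_\gamma$ and $y$ near $\nu_{\gamma^{-1}}$. We orient the line $\nu_\gamma^\perp$ and make the successive values of $\pi_\gamma x$, and those of $\pi_\gamma\gamma y$, positive and increasing. Then (a) and (b) hold, and a nonempty open set of pairs is available at each step.

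If $N\ge3$, we first rotate $\Sigma$ into general position. For each $\gamma\in\Gamma_0$ we ask that the reflection in $\nu_\gamma^\perp$ send no plane of an arc to a plane of an arc. We also ask that no $v_i$ lie in ${\rm Fix}\,\gamma+\R\nu_\gamma$, unless $\gamma$ is a reflection. Then $\pi_\gamma$ maps the arcs into distinct nondegenerate ellipses, and each half-line in (a) meets each plane of an arc at most once. Hence (a) and (b) exclude finitely many $x$, and then finitely many $y$. For an involution that is not a reflection, this includes (b) for $(x,y)$ and $(y,x)$, which reads $\pi_\gamma(x-y)\notin{\rm Fix}\,\gamma$. So a dense set of pairs is available at each step.

A link with ends $x_*,y_*$ keeps its length exactly when $(V-V^\gamma)(x_*)\cdot(x_*-y_*)=0$. This expression is affine in each of $x_*$ and $y_*$. For a reflection, the condition is $V(x_*)\cdot\nu_\gamma=0$. In both cases, if $V\neq V^\gamma$, some available pair violates the condition. So finitely many steps give these algebraic conditions the rank required in (c), for $\varepsilon=1$. The relevant minors are polynomials in $\varepsilon$, so (c) holds for all small $\varepsilon>0$.

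Now choose the subdivision of $\Sigma$, as fine as we wish, so that the segments $[0,v]$ miss the half-lines. Only finitely many $v$ are excluded. Add two subdivision points very near each initial point $x$, one on each side, and move $x$ to the midpoint of their chord. This midpoint becomes a vertex, and both halves of the chord keep its tension. Disjointness and (c) persist.

Finally, fix $\varepsilon$ small. Then the links are pairwise disjoint, and they meet the outer chords and the radial segments only at their ends. Near the bodies this follows from (a). Away from them it follows from (b) and the absence of crossings in the graph on $\Gamma o$. The links meet the chords at angles in $(\pi/3,2\pi/3)$. For small $\rho$ they also miss the inner chords.

\smallskip
\noindent\emph{Step 3: nondegeneracy.} Give the links density $0$. The resulting network is balanced. Any stress vanishes on the links, because the other two edges at an end of a link are collinear. At each vertex, the vectors of the edges of the body satisfy exactly one linear relation, and its coefficients are all nonzero. Since the body is connected, every stress is a multiple of $\omega$.

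Identify $X$ with the maps on the vertices of one body, labelled as in Step 1. Let $\mathcal F_0$ be the space of flexes of the body, and $\mathcal F_1\subset\mathcal F_0$ that of the whole network. The directions of the edges do not depend on $\rho$, so neither do these spaces. We have
\begin{align*}
\frac{Q(q,q)}{|\Gamma|}={}&\frac1\rho\sum c_{vw}|q_{\rho v}-q_{\rho w}|^2+\frac1{1-\rho}\sum\kappa_v|q_v-q_{\rho v}|^2\\
&-\sum c_{vw}|q_v-q_w|^2-4\sum_xc_{vw}\Big|q_x-\frac{q_v+q_w}2\Big|^2,
\end{align*}
where the last sum runs over the ends $x$ of links, with $[v,w]$ the chord through $x$. Let $Q_0$ be the sum of the last three terms at $\rho=0$. Let $\mathcal F_i'\subset\mathcal F_i$ be the subspace where $q_{\rho v}$ does not depend on $v$. As $\rho\to0$, limits of null vectors of $Q|_{\mathcal F_i}$ are null vectors of $Q_0|_{\mathcal F_i'}$. So for small $\rho$ the nullity of the first form is at most that of the second.

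Let $q\in\mathcal F_0'$. Subtracting a constant, assume $q_{\rho v}=0$. The flex conditions give $q_v\cdot v=0$, and $q_v\cdot w+q_w\cdot v=0$ for consecutive points. So $q_v\cdot\tau(v)$ is constant along each arc, and $q_{v_i}\cdot v_j+q_{v_j}\cdot v_i=0$ for all $i,j$. Hence $q_{v_i}=Av_i$ with $A$ skew. By (\ref{bal}), subtracting this rotation does not change $Q_0$, so we may assume $q_{v_i}=0$. On the arc from $v_i$ to $v_j$, the function $\phi_v=v\cdot(v_i+v_j)$ is positive, and (\ref{bal}) gives
$$
\sum c_{vw}|q_v-q_w|^2-\sum\kappa_v|q_v|^2=\sum c_{vw}\phi_v\phi_w\Big|\frac{q_v}{\phi_v}-\frac{q_w}{\phi_w}\Big|^2 .
$$
Thus $Q_0\le0$ on $\mathcal F_0'$, with equality only when $q$ comes from a rigid field $V$. If also $q\in\mathcal F_1'$, then $V$ commutes with $\Gamma$ by (c). We fix $\rho$ small and count dimensions. The null space of $Q|_{\mathcal F_0}$ consists of the rigid fields, and that of $Q|_{\mathcal F_1}$ is $\mathcal T$. So the network is nondegenerate.

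\smallskip
\noindent\emph{Step 4: tension in the links.} Fix a complement $X_0$ of $\mathcal T$ in $X$. A nearby pair $(p,\omega)$ is balanced if and only if the functional $q'\mapsto\sum\omega_e\partial_ep\cdot\partial_eq'$ vanishes on $X_0$. The differential of this condition is
\begin{equation}\label{diff}
(\dot p,\dot\omega)\longmapsto Q(\dot p,\cdot)+\sum_e\dot\omega_e\,\partial_ep\cdot\partial_e(\cdot).
\end{equation}
It maps onto $X_0^*$, since a vector annihilated by its image is a flex in the null space of $Q$. So the balanced pairs form a manifold near our network.

By (c), the functionals that the links define on rigid fields satisfy a linear relation with no zero coefficient. Use these coefficients as the values of $\dot\omega$ on the links. If only $\dot p$ and the densities of the body vary, the annihilator of the image of (\ref{diff}) consists of rigid fields, by Step 3. Hence our choice extends to a vector in the kernel of (\ref{diff}). Moving slightly along the manifold in this direction, we obtain a balanced network satisfying $(N1)$, with $h$ close to that of the body.

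This network is nondegenerate. Indeed, the dimension of the stresses plus the nullity of $Q$ on the flexes is the dimension of
$$\Big\{(q,b):\ q\mbox{ is a flex},\ \ Q(q,\cdot)+\sum b_e\,\partial_ep\cdot\partial_e(\cdot)=0\Big\}.$$
This dimension is upper semicontinuous, and it is always at least $1+\dim\mathcal T$.

Give the sign $\chi(\gamma)$ to the vertices of the body at $\gamma o$ that are not ends of links. Give both ends of each link a common sign, equivariantly. This is possible by (i), because the stabilizer of a link is trivial or is generated by a reflection. The outer chords are struts, so $(N2)$ holds. An automorphism as in $(N3)$ maps the body at $o$ onto the body at some $\gamma o$. It acts as $\gamma$ on the edges of this body, and hence on its vertices. Finally, $h$ is large by (\ref{hbig}).
\end{proof}

\section{The modified problem}

Assume (i), and fix an admissible network with $h\ge8C_0+8$. Let $K>2C_0+1$ be a constant to be fixed in Section 4. The parameter $\ell$ tends to $+\infty$. Constants may depend on $g$, the network and $K$, but not on $\ell$. Recall that $C_0$ depends only on $g$ and $N$.

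Choose $\Gamma$-invariant integers
$$m_e=\frac{\ell^3L_e}{\ell-\log|a_e|}+O(1),$$
different on different orbits, with $(-1)^{m_e}=\sigma_v\sigma_w$ for each strut $e=vw$. Subdivide each edge $e$ into $m_e$ \emph{bonds}. The new graph has $n$ vertices $i$, where $n$ is of order $\ell^2$. Extend the signs so that $\sigma_i$ is constant along cables and alternates along struts. Then $\sigma_{\gamma i}=\chi(\gamma)\sigma_i$. A \emph{configuration} is a family $\x=(x_i)$ of points of $\R^N$. It is equivariant if $x_{\gamma i}=\gamma x_i$.

We need coordinates for configurations. The strain of $q\in X$ is $s_e(q)=\partial_ep\cdot\partial_eq/L_e^2$. By nondegeneracy, the strains are exactly the $\Gamma$-invariant families with $\sum a_eL_es_e=0$. Hence
$$X=\R p\oplus\mathcal T\oplus Y_+\oplus Y_-\oplus Z_c\oplus Z_s,$$
with summands chosen as follows.
\begin{itemize}
\item The space of flexes is $\mathcal T\oplus Y_+\oplus Y_-$. The spaces $Y_\pm$ are $Q$-orthogonal, and $|y|^2=\pm Q(y,y)$ defines a norm on $Y_\pm$.
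\item The strain maps $Z_c$ isomorphically onto the invariant families supported on the cables with $\sum|a_e|L_es_e=0$. The space $Z_s$ is defined in the same way with the struts.
\end{itemize}
Fix Euclidean norms on $\mathcal T$, $Z_c$ and $Z_s$. For an equivariant $\x$ we write
$$(x_v)_{v\in\mathcal V}=\ell^3(\lambda p+q),\qquad q=t+y_++y_-+z,\quad z=z_c+z_s,$$
according to this decomposition. For a general $\x$ we first project $(x_v)$ orthogonally onto $X$. The successive bond vectors along $e=vw$ are written
$$b_j=\frac{x_w-x_v}{m_e}+\theta_j^\parallel\hat e+\theta_j^\perp,\qquad \hat e=\frac{\partial_ep}{L_e},\quad\theta_j^\perp\cdot\hat e=0 .$$
The only constraints on an edge are $\sum_j\theta_j^\parallel=0$ and $\sum_j\theta_j^\perp=0$.

Consider the following two families of functions of $\x$:
$$
\begin{array}{c|ccc|c|c}
 & & & &\mbox{on cables}&\mbox{on struts}\\ \hline
\mathcal P_+&\ell|t|&\ell^{2/3}|y_+|&\ell|z_s|/K&\ell^{-1/4}|\theta_j^\perp|&|\theta_j^\parallel|/K\\
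\mathcal P_-&4|\lambda-1|&\ell^{2/3}|y_-|&\ell|z_c|/K&|\theta_j^\parallel|/K&\ell^{-1/4}|\theta_j^\perp|
\end{array}
$$
They all vanish at exactly one equivariant configuration $\x^0$. Every equivariant configuration splits as $\x=\x^0+\x_++\x_-$, where $\x_\pm$ carries the coordinates that appear in $\mathcal P_\pm$. Let $\Lambda$ be the set of equivariant configurations where all these functions are at most $1$, and $\Lambda_2$ the set where they are at most $2$. The penalization is the $\Gamma$-invariant $C^1$ function
$$
\Phi(\x)=\sum_{\psi\in\mathcal P_+}(\psi(\x)-1)_+^2-\sum_{\psi\in\mathcal P_-}(\psi(\x)-1)_+^2 .
$$
Both $\Phi$ and $\Phi'$ vanish on $\Lambda$.

On $\Lambda_2$ we have $\lambda\in[\frac12,\frac32]$ and $|q|\le C\ell^{-2/3}$. So, with $d_e=|x_w-x_v|/m_e$,
\begin{equation}\label{len}
|b_j|=d_e+\theta_j^\parallel+o(1),\qquad d_e=\lambda\ell-\lambda\log|a_e|+\ell s_e(z)+o(1).
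\end{equation}
In particular, bonds have length $\lambda\ell+O(1)$. By $(N1)$, two points not joined by a bond are at distance at least $(1+c)\lambda\ell$.

We now attach a configuration to a function. Let
$$
{\rm d}(u)=\inf\Big\{\Big\|u-\sum_i\sigma_iw_i(\cdot-x_i)\Big\|_*:\ w_i\in S,\ \x\in\Lambda_2\Big\},\qquad\mathcal N=\{u\in H^1:{\rm d}(u)<2\delta\}.
$$
Let $\bar u(x)$ be the mean of $u$ over $B_1(x)$, and put $c_1=\min_S\bar w(0)$ and $\varrho_u=(|\bar u|-c_1/2)_+^2$. We fix $\delta<\delta_0/4$ small and $R_0$ large. Then, for $u\in\mathcal N$ and an approximating $\x$, the function $\varrho_u$ is supported in $\bigcup B_{R_0}(x_i)$ and has mass at least $c$ in each of these balls. Define
$$\beta_i(u)=\int_{B_{R_0}(x_i)}x\varrho_u\,dx\Big/\int_{B_{R_0}(x_i)}\varrho_u\,dx .$$

This does not depend on the choice of $\x$. Indeed, two choices are within Hausdorff distance $2R_0$, so matching nearest points preserves bonds. The matching therefore permutes $\mathcal V$, which is the set of points with at least three bonds. Since $x_v=\ell^3(\lambda p_v+o(1))$, it fixes each element of $\mathcal V$, and hence every label.

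The map $\beta$ is $C^1$, and $\beta_i'(u)\phi=\int Z_i\phi$, where $|Z_i|\le C$ and $Z_i$ is supported in $B_{2R_0+1}(\beta_i)$. An integration by parts gives
\begin{equation}\label{equiv}
\int Z_i\,(V\cdot\nabla u)=-V(\beta_i(u))\quad\mbox{for every rigid field }V.
\end{equation}

The modified functional is
$$J(u)=I(u)+\Phi(\beta(u)),\qquad u\in\mathcal N .$$
With $\xi_i=\nabla_{x_i}\Phi(\beta(u))$, its critical points solve
$$-\Delta u=g(u)-\sum_i\xi_i\cdot Z_i .\eqno{(P)^*}$$
Since each $\beta_i(u)$ is within $R_0$ of $x_i$, we have $|\xi_i|\le C$ and $|\Phi(\beta(u))|\le Cn$ on $\mathcal N$. Let $H_\chi=\{u\in H^1:u\circ\gamma=\chi(\gamma)u\mbox{ for all }\gamma\in\Gamma\}$. If $u\in\mathcal N\cap H_\chi$, then $\beta(u)$ is equivariant and the gradient of $J$ lies in $H_\chi$.

To localize, let $D(x)=\min_i|x-\beta_i(u)|$ and $\varpi=(e^{\ell/400}-1)^{-1}$. Let $\Theta_r$ equal $0$ where $D\le r$, equal $1$ where $D\ge r+\ell/20$, and equal $\varpi(e^{(D-r)/20}-1)$ in between. Then $|\nabla\Theta_r|\le(\Theta_r+\varpi)/20$. We write $(1-\Theta_{\ell/10})u=\sum_iu_i$, where $u_i$ is supported in $\overline{B_{3\ell/20}(\beta_i)}$. These balls are disjoint.

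\begin{lemma}\label{lower}
If $u\in\mathcal N$ and $J(u)\le nc_0+1$, then $\|u\|^2\le Cn$ and $I(u)\ge\sum_iI(u_i)-Ce^{-c\ell}$.
\end{lemma}

\begin{proof}
Use $|G(s)|\le Cs^2$ near the points $\beta_i$, and (\ref{split}), (\ref{GN}) elsewhere. This gives $I(u)\ge\frac18\|u\|^2-Cn$, and the first assertion follows. With $\Theta=\Theta_{\ell/10}$, (\ref{split}) also gives
$$
I(u)-I((1-\Theta)u)\ge\int\Big(\frac\Theta4-|\nabla\Theta|\Big)(|\nabla u|^2+u^2)-C_1\int\Theta|u|^{2+4/N}.
$$
By (\ref{GN}) with $W=\Theta+\varpi$, the right side is at least $-C\varpi\|u\|^2$.
\end{proof}

\begin{lemma}\label{almost}
Let $\ell\to\infty$, and let $u=u^\ell\in\mathcal N\cap H_\chi$ satisfy $J(u)\le nc_0+o(1)$ and $\|J'(u)\|\le\ell^{-7}$. Then $\beta(u)\in\Lambda_2$ for large $\ell$, $\max_i|\xi_i|\to0$, and there are $w_i\in S$ with
$$\Big\|u-\sum_i\sigma_iw_i(\cdot-\beta_i(u))\Big\|_*\to0 .$$
\end{lemma}

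\begin{proof}
Test $J'(u)$ with $\Theta_{\ell/20}u$, which vanishes on the supports of the $Z_i$. By (\ref{split}) and (\ref{GN}),
$$\int\Theta_{\ell/20}(|\nabla u|^2+u^2)\le C\ell^{-14}+C\varpi n .$$
So $u$ is $O(\ell^{-7})$ in $H^1(\{D\ge\ell/10\})$. Consequently
$$-\Delta u_i-g(u_i)+\xi_i\cdot Z_i=(-\Delta+1)r_i,\qquad\|r_i\|\le C\ell^{-7}.$$
Lemma \ref{comp} gives $\|u_i\|\le C$.

The function $\tilde u=u_i-r_i$ belongs to $H^2$ and solves $-\Delta\tilde u=g(u_i)+r_i-\xi_i\cdot Z_i$. Let $V$ be a smooth field with compact support, $|V|\le\ell$ and $|\nabla V|\le C$. Multiply by $V\cdot\nabla\tilde u$, integrate the left side by parts, and then replace $\tilde u$ by $u_i$. We obtain
$$
\int\nabla u_i\cdot(\nabla V)\nabla u_i-\int\Big(\frac12|\nabla u_i|^2-G(u_i)\Big){\rm div}\,V=-\xi_i\cdot\int Z_i\,(V\cdot\nabla u)+O(\ell^{-6}).
$$
Take $V$ constant on the support of $u_i$ and use (\ref{equiv}). Then take $V=x-\beta_i$ there. This gives
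$$|\xi_i|\le C\ell^{-6},\qquad|P(u_i)|\le C\ell^{-6}.$$
Write $\beta(u)=\x^0+\x_++\x_-$. The entries of $\x_\pm$ are $O(\ell^3)$, so
$$2\sum_{\psi\in\mathcal P_\pm}(\psi-1)_+\psi=|\Phi'(\beta(u))\x_\pm|\le Cn\ell^{-3}\to0 .$$
Thus $\beta(u)\in\Lambda_2$ and $\Phi(\beta(u))\to0$.

Take any sequence of indices $i$. By Lemma \ref{comp}, a subsequence of $\sigma_iu_i(\cdot+\beta_i)$ converges in $H^1$ to a solution $U\neq0$. Its negative part has $\|U^-\|_*\le\delta_0$. Testing with $U^-$ and using (\ref{GN}) shows that $U^-=0$, so $U>0$. Moreover, $P'(U)U=-2\int|\nabla U|^2\le-2Nc_0$. Hence $P(su_i)=0$ for some $s=1+O(\ell^{-6})$. It follows that $I(u_i)\ge c_0-C\ell^{-6}$, uniformly in $i$.

By Lemma \ref{lower}, $\sum I(u_i)\le nc_0+o(1)$. Since $n\ell^{-6}\to0$, we get $\max_iI(u_i)\le c_0+o(1)$. So every limit $U$ is a translate of an element of $S$. Its barycentre is $0$, so $U\in S$.
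\end{proof}

\begin{theorem}\label{crit}
For large $\ell$, the functional $J$ has a critical point $u\in\mathcal N\cap H_\chi$ with $|J(u)-nc_0|\le3\ell^{-8}$.
\end{theorem}

\begin{proof}
Put $\epsilon=\ell^{-8}$ and $\mathcal K=\{u\in H_\chi:{\rm d}(u)\le\delta,\ |J(u)-nc_0|\le3\epsilon\}$. By Lemma \ref{almost}, for large $\ell$,
\begin{equation}\label{ann}
\|J'(u)\|\ge\ell^{-7}\quad\mbox{if }u\in\mathcal K\mbox{ and }{\rm d}(u)\ge\delta/2 .
\end{equation}
For fixed $\ell$, the functions $\sum\xi_i\cdot Z_i$ form a precompact set in $H^{-1}$. So the Palais--Smale condition holds on $\mathcal K$, by Lemma \ref{comp}. Suppose that $\mathcal K$ contains no critical point. Then $\inf_{\mathcal K}\|J'\|>0$.

Take $U_s$ from Lemma \ref{path}, and $s_*>0$ with $\|U_s-U_0\|\le\delta/4$ for $|s|\le s_*$. Let $\eta$ be a radial cut-off, equal to $1$ on $B_{\ell/20}$ and supported in $B_{\ell/10}$. Let $\mathcal Q$ be the convex body of pairs $(s,\x_-)$ such that $s_i\in[-s_*,s_*]$ is constant on orbits and $\x=\x^0+\x_-\in\Lambda_2$. Put
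$$u_{s,\x_-}=\sum_i\sigma_i(\eta U_{s_i})(\cdot-x_i)\in H_\chi .$$
This function has ${\rm d}<\delta/2$ and $\beta=\x$, and
$$J(u_{s,\x_-})=\sum_iI(U_{s_i})+\Phi(\x)+O(e^{-c\ell}).$$
The right side is at most $nc_0+\epsilon$ on $\mathcal Q$, and at most $nc_0-c$ on $\partial\mathcal Q$.

Deform these functions in $H_\chi$ by a descending pseudo-gradient flow of speed at most $1$, along which $J$ drops by at least $\frac12\|J'\|$ per unit of length. Cut the flow off between the levels $nc_0-2\epsilon$ and $nc_0-3\epsilon$. By (\ref{ann}), passing from ${\rm d}=\delta/2$ to ${\rm d}=\delta$ would lower $J$ by at least $\delta\ell^{-7}/4>4\epsilon$. So the flow stays in $\{{\rm d}<\delta\}$ and exists for all time. After a finite time $J\le nc_0-2\epsilon$ on the whole deformed family, and the functions on $\partial\mathcal Q$ have not moved.

Map a point of $\mathcal Q$, with deformed function $u$, to $\big((-P(u_i))_i,\ \beta(u)_-\big)$. Where $s_i=\pm s_*$, the $i$-th component has the sign of $s_i$. On the rest of $\partial\mathcal Q$, the last component equals $\x_-\ne0$. So the map has degree one and vanishes somewhere. There $I(u_i)\ge c_0$ for all $i$, and $\Phi(\beta(u))\ge0$. Lemma \ref{lower} gives $J(u)\ge nc_0-Ce^{-c\ell}$, a contradiction.
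\end{proof}

From now on $u$ is this critical point, $\x=\beta(u)$ and $\Psi_0=\Psi(\lambda\ell)$. The right side of $(P)^*$ is bounded. So Lemma \ref{almost} and elliptic estimates give $\x\in\Lambda_2$ and
\begin{equation}\label{unif}
\Big\|u-\sum_i\sigma_iw_i(\cdot-x_i)\Big\|_{L^\infty}\to0 .
\end{equation}
In particular $|u|<M_0$.

\begin{lemma}\label{force}
There are equivariant vectors $F_{ij}=-F_{ji}$, one for each oriented bond, such that
\begin{equation}\label{F}
F_{ij}=\sigma_i\sigma_j\kappa_{ij}\Psi(|x_j-x_i|)\Big(\frac{x_j-x_i}{|x_j-x_i|}+O(\ell^{-1})\Big),\qquad|\log\kappa_{ij}|\le C_0,
\end{equation}
and, for every variation $\dot\x$,
\begin{equation}\label{work}
\Phi'(\x)\dot\x+\sum_{\rm bonds}F_{ij}\cdot(\dot x_j-\dot x_i)=O(e^{-c\ell}\Psi_0)\max_i|\dot x_i| .
\end{equation}
Moreover, $\Phi'(\x)\dot\x=0$ if $\dot x_i=V(x_i)$ for a rigid field $V$.
\end{lemma}

\begin{proof}
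Given $\varepsilon>0$, (\ref{unif}) provides $R$ such that $\Delta|u|\ge(1-\varepsilon/2)^2|u|$ on $\{D>R\}$. Comparison with a radial solution in $B_{D(x)-R}(x)$ gives $|u|+|\nabla u|\le C_\varepsilon e^{-(1-\varepsilon)D}$. Multiplying $(P)^*$ by $V\cdot\nabla u$ and using (\ref{equiv}), we get $\sum\xi_i\cdot V(x_i)=0$. This is the last assertion.

Let $\Omega_i$ be the Voronoi cell of $x_i$, and let $f_i=f(u)1_{\Omega_i}-\xi_i\cdot Z_i$. Then $u=\sum k*f_i$ and $|f_i(x)|\le Ce^{-(1+\alpha/2)|x-x_i|}$. For all $i,j$ define
$$F_{ij}=\iint f_i(x)f_j(y)\nabla k(x-y)\,dx\,dy=-F_{ji}.$$
By (\ref{equiv}), with $\nu$ the outer normal,
$$\sum_{j\ne i}F_{ij}=\int f_i\nabla u=\xi_i+\int_{\partial\Omega_i}\Big(G(u)+\frac{u^2}2\Big)\nu\,dS .$$
On $\partial\Omega_i$ we have $D\ge\lambda\ell/2-C$, and the integrand is $O(e^{-(2+\alpha/2)D})$. Since $\Omega_i$ is convex, the boundary term is $O(e^{-c\ell}\Psi_0)$.

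Write $x_j-x_i=d\mathbf e$ with $|\mathbf e|=1$, and put $z=(y-x_j)-(x-x_i)$. For $|z|\le d^{1/3}$,
$$\nabla k(x-y)=c_N\Psi(d)e^{-z\cdot\mathbf e}\big(\mathbf e+O((1+|z|^2)/d)\big).$$
In general $|\nabla k(x-y)|\le Ce^{-d+|z|}(1+|x-y|^{1-N})$, so the region $|z|>d^{1/3}$ contributes $O(e^{-d-cd^{1/3}})$. Therefore
$$
F_{ij}=c_N\Psi(d)\Big(\int f_i\,e^{(x-x_i)\cdot\mathbf e}dx\int f_j\,e^{-(y-x_j)\cdot\mathbf e}dy\ \mathbf e+O(d^{-1})\Big).
$$
By (\ref{unif}) and dominated convergence, the two integrals equal $\sigma_iA(w_i)+o(1)$ and $\sigma_jA(w_j)+o(1)$. With (\ref{C0}), this proves (\ref{F}). It also shows that pairs not joined by a bond contribute $O(e^{-c\ell}\Psi_0)$. Multiplying the formula for $\xi_i$ by $\dot x_i$ and summing gives (\ref{work}).
\end{proof}

\section{Proof of Theorem \ref{main}}

Clearly (iii) implies (ii). To see that (ii) implies (i), we recall the argument of \cite{EL}. Suppose that a bound state $v$ is odd in $x_1$. Then $|\Delta v|\le C|v|$ and $v\in H^2$. Multiplying the equation by $\partial_1v$ and integrating over $\{x_1>0\}$ gives $\partial_1v=0$ on $\{x_1=0\}$. So $v1_{\{x_1>0\}}$ solves the equation in $\R^N$. It vanishes by unique continuation, a contradiction.

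Now assume (i), and let $u$ and $\x$ be as above. We show that $\x\in\Lambda$ for large $\ell$. Call a coordinate \emph{inactive} if the corresponding $\psi$ satisfies $\psi(\x)\le1$. If a coordinate is active, we will find a variation for which the two terms on the left of (\ref{work}) cannot cancel.

\begin{claim}
All $\theta_j^\parallel$ and $\theta_j^\perp$ are inactive.
\end{claim}

Fix an edge $e$, and let $F_j$ be the force (\ref{F}) on its $j$-th bond. For a unit vector $\mathbf n$ and $j\neq j'$, vary $b_j$ by $\mathbf n$ and $b_{j'}$ by $-\mathbf n$. Keep the other bonds and the vertices of the network fixed. Then (\ref{work}) becomes
\begin{equation}\label{micro}
\Phi'(\x)\dot\x+(F_j-F_{j'})\cdot\mathbf n=O(e^{-c\ell}\Psi_0).
\end{equation}
We treat a cable. For a strut, both terms change sign.

Suppose that some $|\theta^\parallel|$ exceeds $K$. Let $\theta_j^\parallel$ be the largest value and $\theta_{j'}^\parallel$ the smallest, and take $\mathbf n=\hat e$. The values add up to zero, so $\theta_j^\parallel\ge0\ge\theta_{j'}^\parallel$ and their difference exceeds $K$. The first term in (\ref{micro}) is then nonpositive. By (\ref{len}) and (\ref{F}), $|F_j|\le\frac12|F_{j'}|$, so the second term is at most $-c\Psi_0$. This is impossible. Hence (\ref{micro}) shows that $F_j\cdot\hat e$ is independent of $j$, up to $O(e^{-c\ell}\Psi_0)$.

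Suppose next that $|\theta_j^\perp|>\ell^{1/4}$. Take $\mathbf n=\theta_j^\perp/|\theta_j^\perp|$, and choose $j'$ with $\theta_{j'}^\perp\cdot\mathbf n\le0$. The first term in (\ref{micro}) is nonnegative. By (\ref{F}), the second equals
$$(F_j\cdot\hat e)\Big(\frac{(\theta_j^\perp-\theta_{j'}^\perp)\cdot\mathbf n}{d_e}+O(\ell^{-1})\Big)\ge c\ell^{-3/4}\Psi_0 .$$
This contradiction proves the claim.

\medskip
By (\ref{micro}), all bonds of $e=vw$ now carry the same force, up to $O(e^{-c\ell}\Psi_0)$. Let $T_e$ be the length of their mean force, with the sign of $a_e$. By (\ref{F}), all these bonds have the same direction up to $O(\ell^{-1})$. So the mean force is $T_e\big(\frac{x_w-x_v}{|x_w-x_v|}+O(\ell^{-1})\big)$. Averaging $\log|F_j|$ over $j$ and using (\ref{len}), we get
\begin{equation}\label{T}
\Big|\log\frac{T_e}{a_e\Psi_0}-(\lambda-1)\log|a_e|+\ell s_e(z)\Big|\le C_0+o(1).
\end{equation}
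For $q'\in X$, vary the vertices of the network by $\ell^3q'$ and keep all $\theta$ fixed. Then (\ref{work}) gives
\begin{equation}\label{macro}
\ell^{-3}\Phi'(\x)\dot\x+W(q')=O(\ell^{-1}\Psi_0|q'|),\qquad W(q')=\sum_eT_e\,dL_e(\lambda p+q)q' .
\end{equation}
Since $q\to0$,
\begin{equation}\label{W}
W(q')=\sum_eT_eL_es_e(q')+o(\Psi_0)|q'| .
\end{equation}

\begin{claim}
If $K$ is large enough, depending only on $g$ and the network, then $z_c$ and $z_s$ are inactive.
\end{claim}

Suppose that $\ell|z_c|>K$, and take $q'=\ell z_c$. Then $\Phi'(\x)\dot\x<0$. On the cables, the numbers $r_e=\ell s_e(z)=s_e(q')$ have weighted mean zero, so $\min r_e\le-cK$. By (\ref{T}), $T_e$ lies between $c\Psi_0e^{-r_e}$ and $C\Psi_0e^{-r_e}$. These constants do not depend on $K$. Since $re^{-r}\le1$,
$$W(q')\le(C-cKe^{cK}+o(1))\Psi_0\le-\Psi_0$$
for large $K$. This contradicts (\ref{macro}). For $z_s$, both signs are reversed. We fix $K$ accordingly.

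\begin{claim}
The coordinate $\lambda$ is inactive, and $T_e=\tau a_e(1+o(1))$ for some $\tau\ge c\Psi_0$.
\end{claim}

Apply (\ref{macro}) and (\ref{W}) to all $q'\in Z_c\oplus Z_s$. We find $\tau_c$ and $\tau_s$ such that $T_e/a_e=\tau_c+o(\Psi_0)$ on the cables and $T_e/a_e=\tau_s+o(\Psi_0)$ on the struts. By (\ref{T}), both numbers are comparable to $\Psi_0$. Average (\ref{T}) with the weights $|a_e|L_e$, first over the cables and then over the struts. The terms $s_e(z)$ drop out, and we obtain
$$\big|\log(\tau_c/\tau_s)-(1-\lambda)h\big|\le2C_0+o(1).$$
Now take $q'=p$, for which $W(p)=\tau_c-\tau_s+o(\Psi_0)$. Recall that $h\ge8C_0+8$. If $\lambda<3/4$, then $\tau_c>2\tau_s$ and $\Phi'(\x)\dot\x>0$. If $\lambda>5/4$, then $\tau_s>2\tau_c$ and $\Phi'(\x)\dot\x<0$. Both cases contradict (\ref{macro}). So $\lambda$ is inactive, and (\ref{macro}) gives $\tau_c=\tau_s+o(\Psi_0)$.

\begin{claim}
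The coordinates $y_+$, $y_-$ and $t$ are inactive.
\end{claim}

Suppose that $|y_\pm|>\ell^{-2/3}$. Then $|q|\le C|y_\pm|$ and $|z|=o(|y_\pm|)$. Since $y_\pm$ is a flex,
$$dL_e(\lambda p+q)y_\pm=\frac{\partial_eq\cdot\partial_ey_\pm}{\lambda L_e}+O(|q|^2|y_\pm|).$$
Hence
$$W(y_\pm)=\frac\tau\lambda\big(Q(q,y_\pm)+o(|y_\pm|^2)\big)=\pm\frac\tau\lambda|y_\pm|^2(1+o(1)).$$
This has the same sign as $\Phi'(\x)\dot\x$ and dominates the right side of (\ref{macro}), a contradiction.

Only $t$ remains. Write $t_v=Ap_v+b$, and apply the last assertion of Lemma \ref{force} to $V(x)=Ax/\lambda+\ell^3b$. This variation changes $t$ at the rate $t+o(|t|)$. The other terms of $\Phi$ have zero derivative at $\x$. So $(\ell|t|-1)_+=0$, and the claim is proved.

\medskip
We have shown that $\x\in\Lambda$. Thus all $\xi_i$ vanish, and $u$ solves $(P)$ with the original $g$, because $|u|<M_0$. It changes sign by (\ref{unif}), and $I(u)=J(u)=nc_0+o(1)\to+\infty$.

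Finally, let $(T,\sigma)\in{\rm Sym}(u)$. Then $\varrho_u\circ T=\varrho_u$, so $T$ permutes the points $x_i$. It preserves distances, and hence bonds. It therefore induces an automorphism of $(\mathcal V,\mathcal E)$ that preserves the numbers $m_e$, and with them each orbit of edges. By $(N3)$, $T$ agrees with some $\gamma\in\Gamma$ on a set of points $x_v$ that spans $\R^N$ affinely. Thus $T=\gamma$, and $\sigma=\chi(\gamma)$ because $u\in H_\chi$. This proves (iii) and completes the proof of Theorem \ref{main}. \qed

\end{document}
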